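\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\V}{\mathcal V}
\newcommand{\hn}{\widehat\nabla}

\begin{document}
\title[Vacuum spacetimes without constant mean curvature slices]{Open Sets of Vacuum Spacetimes without Constant Mean Curvature Slices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, 83C05; Secondary 53C27, 58J30}

\begin{abstract}
The study of spatially closed vacuum spacetimes often starts from a Cauchy hypersurface of constant mean curvature. Vacuum spacetimes without such a hypersurface exist, and it has been an open problem whether their initial data can fill an open set. In this paper, we show that they can. On every closed orientable three-manifold with at least two aspherical prime factors, we find a non-empty open and closed set of vacuum initial data in whose developments the mean curvature of every spacelike Cauchy hypersurface changes sign. The data are obtained from localized deformations of scalar curvature, and they are detected by the spectral flow of Witten's Dirac operator. Finally, we construct infinitely many open sets of such data on every closed spin manifold of dimension $4k\geq 8$, including the sphere.
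\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 3$, and let $\V(M)$ be the set of smooth solutions $(g,K)$ of the vacuum constraint equations
\begin{equation}\label{constraints}
R(g)-|K|^2+(\tr K)^2=0,\qquad \Div K-d\tr K=0 .
\end{equation}
We give $\V(M)$ the $C^1\times C^0$ topology. Its open sets are then also open in the smooth topology. Every $(g,K)\in\V(M)$ has a maximal globally hyperbolic vacuum development \cite{cbg}. By a \emph{slice} we mean a smooth spacelike Cauchy hypersurface of this spacetime. Slices of constant mean curvature (CMC) have a special role: the conformal method decouples on them, and they provide a canonical time coordinate.

Chru\'sciel, Isenberg, and Pollack \cite{cip} proved that some vacuum developments have no CMC slice. This leaves the question of whether such developments are exceptional, so that one could still assume a CMC slice when studying generic spacetimes. In other words, \emph{is there a non-empty open set of vacuum data whose developments have no CMC slice?} See \cite{cgp} and, in particular, the survey of Dilts and Holst \cite{dh}. In this paper, we show that the answer is yes.

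We call $(g,K)\in \V(M)$ \emph{mixed} if the mean curvature of every slice of its development takes both positive and negative values. Such a development has no CMC slice.

\begin{thm}\label{thm-three}
Let $M$ be a closed connected orientable three-manifold with at least two aspherical factors in its prime decomposition. Then $\V(M)$ has a non-empty open and closed subset that consists of mixed data.
\end{thm}

Thus no deformation of these data through vacuum data, however large, produces a spacetime with a CMC slice.

To state a version in all dimensions, put $X^\sharp=X$ if $X$ is an even-dimensional manifold and $X^\sharp=X\times \Sp^1$ otherwise. A \emph{bundle} will be a Hermitian vector bundle with a unitary connection. A sequence of bundles $E_j$ on a closed manifold is \emph{almost flat} if the operator norms of the curvatures $R^{E_j}$ tend to zero uniformly. We call a closed connected spin manifold $X$ \emph{large} if $X^\sharp$ carries an almost flat sequence for which all the indices $\ind(X^\sharp,E_j)$ of the twisted Dirac operators are non-zero. This is a form of Gromov's condition of infinite $K$-area.

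\begin{thm}\label{thm-large}
Let $X_-$ and $X_+$ be large manifolds of dimension $n\geq3$. Then $\V(X_-\#X_+)$ has a non-empty open subset that consists of mixed data.
\end{thm}

The following examples indicate the scope of this hypothesis.

\begin{example}
A closed connected spin manifold with $\hat A(X)\neq0$ is large, with $E_j$ trivial. So Theorem \ref{thm-large} applies to the connected sum of two K3 surfaces.
\end{example}

\begin{example}
A compactly enlargeable spin manifold $X$, such as a torus, is large. Indeed, by \cite{gl-spin} there are bundles with arbitrarily small curvature and non-zero index on finite covers of $X^\sharp$. Taking the direct image on $X^\sharp$ changes neither the norm of the curvature nor the index.
\end{example}

\begin{example}\label{ex-three}
A closed connected orientable three-manifold with an aspherical prime factor is spin and compactly enlargeable \cite{kn}. Hence it is large.
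\end{example}

In many dimensions, the spin condition is the only hypothesis we need. For a spin manifold $M$, let $\V^*(M)\subset\V(M)$ be the set of data for which the universal cover of the development has no non-zero parallel spinor. This subset is open, by Proposition \ref{prop-coercive}.

\begin{thm}\label{thm-sphere}
Let $M$ be a closed connected spin manifold of dimension $4k\geq8$. Then $\V^*(M)$ has infinitely many pairwise disjoint non-empty open and closed subsets that consist of mixed data.
\end{thm}

Our construction rests on the localized deformation and gluing theorems of Corvino, Eichmair, and Miao \cite{cem}, which develop the method of \cite{corvino}. If $K=\pm g$, then \eqref{constraints} reduces to $R(g)=-n(n-1)$. Since small errors in the scalar curvature can be removed by compactly supported deformations, we can find solutions of this equation that are \emph{exactly} Kottler metrics of a prescribed small mass near a boundary sphere. (For related constructions of exact Kottler ends, see \cite{cd,cpp}.) Past such a collar, the constraints can be solved explicitly so as to pass from $K=g$ to $K=-g$. This joins an expanding universe to a contracting one.

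That picture is due to Bartnik \cite{bartnik}, who found a dust spacetime without CMC slices on the connected sum of two three-tori. Ling and Ohanyan \cite{lo} extended his example to sums of flat or hyperbolic manifolds. The vacuum example of \cite{cip}, which follows a proposal of Eardley and Witt, also lives on the sum of two tori. It has an isometry that exchanges the summands and takes $K$ to $-K$. A CMC slice and its mirror image would then be barriers for a maximal slice, which the topology forbids. This argument uses the exact symmetry and does not apply to nearby data. To our knowledge, no open set of examples was known, and no example with spherical slices.

In place of the symmetry we use a spectral flow of the operator of Witten \cite{witten}. The idea of using index theory of this operator to separate components of a space of initial data is due to Gl\"ockle \cite{g1,g2}. He showed that, on suitable manifolds including the enlargeable spin ones, everywhere expanding and everywhere contracting data cannot be joined under the strict dominant energy condition. Ammann and Gl\"ockle \cite{ag} studied the role of parallel spinors in the borderline case. Here we realize further values of such invariants by vacuum data, and we show that these values rule out CMC slices. In our examples the invariant is the index of the contracting part alone. This computation is related to the domain wall formula of \cite{domainwall}.

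We define the invariant in Section \ref{sec-invariant} and construct the data in Sections \ref{sec-collar} and \ref{sec-gluing}. Theorems \ref{thm-three} and \ref{thm-large} are proved in Section \ref{sec-proofs}. In the last section we prove Theorem \ref{thm-sphere} and relate it to the closed universe recollapse conjecture.

\section{A spectral invariant of vacuum initial data}\label{sec-invariant}

\subsection{Spectral flow}
Let $W$ be a closed spin manifold of even dimension and $E$ a bundle on $W$. Given a metric $G$ and a smooth real function $f$, consider the self-adjoint elliptic operator
\[
B(G,f)=D+f\Gamma
\]
on $E$-valued spinors. Here $D$ is the twisted Dirac operator and $\Gamma$ is the chirality involution. Thus $\Gamma$ is Hermitian and parallel, and it anticommutes with Clifford multiplication and with $D$. Our convention is $v\cdot v\cdot\psi=-|v|^2\psi$. Unmarked norms are $L^2$ norms.

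We identify the spaces of $L^2$ spinors for different metrics isometrically as in \cite{bg}. For $G'$ near $G$ in $C^1$, we then have
\begin{equation}\label{perturb}
\|(B(G',f')-B(G,f))\psi\|\leq C\big(\|G'-G\|_{C^1}+\|f'-f\|_{C^0}\big)\|\psi\|_{H^1}.
\end{equation}
The $H^1$ norm is defined using the twisted connection. The constant is independent of $E$, because the identification acts on the spinor factor only. Integration by parts gives, for every real Lipschitz function $\chi$,
\begin{equation}\label{sign}
\mathrm{Re}\int_W\langle B(G,f)\psi,\chi\Gamma\psi\rangle=\int_W\chi f|\psi|^2+\frac12\int_W\langle d\chi\cdot\Gamma\psi,\psi\rangle .
\end{equation}
Taking $\chi=1$, we see that $B(G,f)$ is invertible if $f>0$ everywhere or $f<0$ everywhere.

Recall that the spectral flow of a path of self-adjoint elliptic operators with invertible endpoints is the net number of eigenvalues that cross zero upwards \cite{aps}. It is additive under concatenation and direct sums, and it is invariant under homotopies that keep the endpoints invertible. If $B(G,f)$ is invertible, let $\nu(G,f;E)$ be the spectral flow of
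\[
B(G,(1-s)f+s),\qquad 0\leq s\leq1 .
\]

\begin{lemma}\label{lem-nu}
The integer $\nu(G,f;E)$ is constant along paths of pairs $(G,f)$ for which $B(G,f)$ is invertible. When it is defined, it equals $0$ if $f\geq0$, and it equals $\ind(W,E)$ if $f\leq0$.
\end{lemma}

\begin{proof}
The first assertion follows from homotopy invariance, since $B(G,1)$ is always invertible. If $f\geq0$, all operators in the defining path are invertible. If $f\leq0$, the linear path from $f$ to $-1$ gives invertible operators, so we may assume that $f=-1$. For every constant $a$, the operator $D+a\Gamma$ preserves $(\ker D)^\perp$ and is invertible there, since its square is $D^2+a^2$. On $\ker D$ it equals $a\Gamma$. Hence the spectral flow from $a=-1$ to $a=1$ is the trace of $\Gamma$ on $\ker D$, which is the index.
\end{proof}

\subsection{Parallel spinors}
Let $M$ be spin and $(g,K)\in\V(M)$. If $n$ is odd, we fix a spin structure on $\Sp^1$ and extend the data to $M^\sharp$ as $(g+d\theta^2,K\oplus0)$. The extended data satisfy \eqref{constraints}, and they are induced by the product of the development with $\Sp^1$. In either parity we denote the metric on $M^\sharp$ by $g^\sharp$, and we put
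\[
\hn_v\psi=\nabla_v\psi-\tfrac12K(v)\cdot\Gamma\psi,\qquad B_{g,K}=B(g^\sharp,\tfrac12\tr K).
\]
Conjugation by $\Gamma$ changes the sign of $K$ in $\hn$. Up to this conjugation, $\hn$ is the restriction of the spin connection of the spacetime, and $B_{g,K}=\sum e_i\cdot\hn_{e_i}$ is Witten's operator; see \cite{witten,ag}.

\begin{lemma}\label{lem-parallel}
For $(g,K)\in\V(M)$, the following are equivalent.
\begin{enumerate}
\item[a)] $(g,K)\in\V^*(M)$.
\item[b)] The universal cover of $M^\sharp$ has no non-zero $\hn$-parallel spinor.
\item[c)] Each point of $M^\sharp$ is an interior point of a smoothly embedded closed ball that has no non-zero $\hn$-parallel spinor.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $n$, multiplying the spacetime by a circle does not change the action of the restricted holonomy group on spinors. So we may work with the spacetime whose slice is $M^\sharp$. Then b) implies a) by restriction.

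Conversely, let $\psi\neq0$ be $\hn$-parallel on the universal cover of $M^\sharp$. This is a Cauchy hypersurface of the universal cover of the spacetime. Let $\overline\nabla$ and $\mathcal D$ be the connection and the Dirac operator of that cover. The square of a twisted Dirac operator is normally hyperbolic, so its Cauchy problem is well posed \cite{bgp}. In particular, a solution of a twisted Dirac equation that vanishes on the Cauchy hypersurface vanishes identically. Solve $\mathcal D^2\Psi=0$ with initial value $\psi$ and zero normal derivative. Then $\overline\nabla\Psi=0$ initially, and so $\mathcal D\Psi=0$ everywhere. Commuting derivatives gives
\[
e^b\cdot\overline\nabla_b\overline\nabla_a\Psi=\overline\nabla_a\mathcal D\Psi\pm\tfrac12\Ric(e_a)\cdot\Psi=0 .
\]
Thus $\overline\nabla\Psi$ solves the Dirac equation twisted by the cotangent bundle, and therefore vanishes. This shows that a) implies b).

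Clearly c) implies b). Assume b), and fix $p\in M^\sharp$. The elements of the holonomy algebra of $\hn$ at $p$ have trivial common kernel. By the Ambrose--Singer theorem, there are finitely many paths issuing from $p$ such that the curvature endomorphisms at their endpoints, transported back to $p$, have trivial common kernel. This persists under small perturbations of the paths. Since $\dim M^\sharp\geq4$, we may assume that the paths form an embedded tree. A regular neighborhood of this tree is a ball as in c), because the curvature annihilates parallel spinors.
\end{proof}

\begin{prop}\label{prop-three}
If $M$ is a closed connected orientable three-manifold with $\pi_2(M)\neq0$, then $\V^*(M)=\V(M)$.
\end{prop}

\begin{proof}
Suppose that the restricted holonomy group $H$ of a development fixes a non-zero spinor. The stabilizer in $SL(2,\mathbb C)$ of a non-zero Weyl spinor is the group of null rotations about a null line, so $H$ is contained in such a group.

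If $H$ is trivial, the universal cover $\widetilde M$ immerses isometrically into Minkowski space as a complete spacelike hypersurface. Its projection to $\R^3$ does not decrease lengths, and is therefore a covering map. This contradicts $\pi_2(M)\neq0$.

If $H$ is non-trivial, it preserves exactly one null line. As $H$ is normal in the full holonomy group, the spacetime has a parallel null line field $L$. The planes $L^\perp\cap TM$ define a transversely oriented foliation of $M$. The tangent bundle of a leaf is isometric to the restriction of $L^\perp/L$. The connection of $L^\perp/L$ is metric and torsion-free under this identification. It is flat because $H$ acts trivially on $L^\perp/L$. So all leaves are complete flat surfaces.

Since $\pi_2(M)\neq0$, Novikov's theorem \cite{novikov} gives a spherical leaf or a Reeb component. A sphere is not flat. An interior leaf of a Reeb component is a plane that is exhausted by discs whose boundaries have bounded length, as these boundaries can be chosen to converge to a meridian of the boundary torus. The Euclidean plane has no such exhaustion, a contradiction.
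\end{proof}

\subsection{Coercivity estimate for $B_{g,K}$}
When $B_{g,K}$ is invertible on $E$-valued spinors, we write $\nu(g,K;E)$ for $\nu(g^\sharp,\frac12\tr K;E)$.

\begin{prop}\label{prop-coercive}
Let $(g,K)\in\V^*(M)$. There are $\epsilon>0$ and a neighborhood $\mathcal O$ of $(g,K)$ in $\V(M)$ such that $\mathcal O\subset\V^*(M)$, and such that for every bundle $E$ on $M^\sharp$ with $|R^E|\leq\epsilon$, the integer $\nu(g',K';E)$ is defined and constant for $(g',K')\in\mathcal O$.
\end{prop}

\begin{proof}
The endomorphism $v\cdot\Gamma$ is Hermitian and has square $|v|^2$. It follows that
\begin{align*}
\hn^*\hn&=\nabla^*\nabla+\tfrac14|K|^2+\tfrac12(\Div K)\cdot\Gamma,\\
B_{g,K}^2&=D^2+\tfrac14(\tr K)^2+\tfrac12(d\tr K)\cdot\Gamma .
\end{align*}
The Lichnerowicz formula and \eqref{constraints} now give Witten's inequality in the form
\begin{equation}\label{witten}
\|B_{g,K}\psi\|^2\geq\|\hn\psi\|^2-C_n\epsilon\|\psi\|^2 .
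\end{equation}

Cover $M^\sharp$ by finitely many balls $P$ as in Lemma \ref{lem-parallel} c). By the Rellich lemma, untwisted spinors satisfy
\begin{equation}\label{poincare}
\|\psi\|_{H^1(P)}\leq C\|\hn\psi\|_{L^2(P)} .
\end{equation}
This estimate persists, with a larger constant, under $C^1\times C^0$ small changes of the data. Hence $\V^*(M)$ is open.

The estimate \eqref{poincare} also holds, with the same constant, for spinors with values in a trivial bundle of any rank. Identify $P$ with a Euclidean ball and trivialize $E$ by parallel transport along rays. The connection form then has operator norm at most $C_P\epsilon$, where $C_P$ is independent of $E$. For small $\epsilon$ we can absorb this term, so \eqref{poincare} holds for $E$-valued spinors with a constant independent of $E$. Summing over the balls, using \eqref{witten}, and decreasing $\epsilon$, we obtain
\[
\|\psi\|_{H^1}\leq C\|B_{g,K}\psi\|,
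\]
again with $C$ independent of $E$. By \eqref{perturb}, there is a convex $C^1\times C^0$ neighborhood of $(g^\sharp,\frac12\tr K)$, independent of $E$, on which $B(G,f)$ is invertible. The assertion follows from Lemma \ref{lem-nu}.
\end{proof}

\subsection{An obstruction to CMC slices}

\begin{thm}\label{thm-criterion}
Let $M$ be a closed connected spin manifold, and let $E_j^-$ and $E_j^+$ be almost flat sequences on $M^\sharp$. Let $\mathcal U$ be the set of $(g,K)\in\V^*(M)$ such that
\[
\nu(g,K;E_j^-)\neq0\quad\text{and}\quad\nu(g,-K;E_j^+)\neq0\quad\text{for all sufficiently large }j.
\]
Then $\mathcal U$ is open and closed in $\V^*(M)$, and it consists of mixed data.
\end{thm}

\begin{proof}
Note that $\V^*(M)$ is invariant under $K\mapsto-K$. By Proposition \ref{prop-coercive}, each point of $\V^*(M)$ has a neighborhood and an index $j_0$ such that the integers in question are defined and constant on that neighborhood for all $j\geq j_0$. So $\mathcal U$ is open and closed. By Lemma \ref{lem-nu}, data in $\mathcal U$ satisfy neither $\tr K\geq0$ everywhere nor $\tr K\leq0$ everywhere.

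Let $(g,K)\in\mathcal U$, let $S_0$ be the initial slice of its development, and let $S_1$ be any other slice. By \cite{bs}, there are smooth functions $t_0,t_1$ with past-directed timelike gradients such that $S_i=\{t_i=0\}$. For $0\leq s\leq1$, the function $t_s=(1-s)t_0+st_1$ also has past-directed timelike gradient. It changes sign along every inextendible causal curve, so $S_s=\{t_s=0\}$ is a slice. All these slices lie in the set
\[
\{t_0t_1\leq0\}=\big(J^+(S_0)\cap J^-(S_1)\big)\cup\big(J^-(S_0)\cap J^+(S_1)\big),
\]
which is compact by global hyperbolicity. Hence $\{(x,s):t_s(x)=0\}\to[0,1]$ is a proper submersion, and the $S_s$ are the images of a smooth family of embeddings of $M$ starting at the given one. The induced data form a path in $\V^*(M)$, since they have the same development. This path stays in $\mathcal U$. Therefore the mean curvature of $S_1$ takes both signs.
\end{proof}

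\section{Constant scalar curvature metrics with a prescribed collar}\label{sec-collar}

\subsection{Localized deformation and gluing}
Following \cite{cem}, a metric $g$ is \emph{$V$-static} on a connected open set if the equation
\begin{equation}\label{vstatic}
-(\Delta_gu)g+\nabla^2_gu-u\Ric(g)=\kappa g
\end{equation}
has a solution $(u,\kappa)\neq(0,0)$ there with $\kappa$ constant. It is \emph{static} if there is such a solution with $\kappa=0$. We use the following special cases of the results of that paper.

\begin{thm}[{\cite[Theorem 1.2]{cem}}]\label{thm-local}
Let $(\overline U,g_0)$ be a smooth compact connected Riemannian manifold with boundary that is not $V$-static on its interior $U$. Let $U_0$ be open and compactly contained in $U$, and let $0<\alpha<1$. Suppose that $g$ is a smooth metric sufficiently close to $g_0$ in $C^{4,\alpha}$, and that $\sigma$ is a smooth function supported in $U_0$ and sufficiently small in $C^{0,\alpha}$. Then there is a smooth metric $\gamma$ with $R(\gamma)=R(g)+\sigma$ such that $\gamma-g$ has compact support in $U$.
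\end{thm}

\begin{thm}[{\cite[Theorem 1.6]{cem}}]\label{thm-sum}
For $i=1,2$, let $(M_i,g_i)$ be a smooth closed manifold of dimension $n\geq3$ with $R(g_i)=-n(n-1)$, and let $U_i\subset M_i$ be a non-empty smooth domain on which $g_i$ is not $V$-static. Then $M_1\#M_2$ has a smooth metric of scalar curvature $-n(n-1)$ that equals $g_i$ on $M_i\setminus U_i$.
\end{thm}

The next two lemmas verify the hypotheses in the cases we need.

\begin{lemma}\label{lem-puncture}
Let $(X,g)$ be closed and connected, of constant negative scalar curvature, and not Einstein. Then $g$ is not $V$-static on the complement of sufficiently small closed balls about finitely many given points.
\end{lemma}

\begin{proof}
By \cite[Example 1.3]{cem}, $g$ is not $V$-static on $X$. Equation \eqref{vstatic} is equivalent to
\[
\nabla^2_gu=u\Big(\Ric(g)-\frac{R(g)}{n-1}g\Big)-\frac{\kappa}{n-1}g .
\]
So its solutions correspond to parallel sections $(u,du,\kappa)$ for a smooth connection on a vector bundle of rank $n+2$ over $X$. As the balls shrink, the solution spaces on their complements decrease, and hence stabilize. An element of the limiting space is a parallel section on the punctured manifold. Integration along radial lines shows that it is bounded. It is then Lipschitz, and it extends as a parallel section across the punctures. Thus it vanishes.
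\end{proof}

\begin{lemma}\label{lem-cone}
Let $(Y,h)$ be a closed connected manifold of dimension $n-1$ with $R(h)=(n-1)(n-2)$. If $h$ is neither Einstein nor static, then the cone metric $g_c=dr^2+r^2h$ is not $V$-static on $(1,4)\times Y$.
\end{lemma}

\begin{proof}
We have $\Ric(g_c)=\Ric(h)-(n-2)h$ and $R(g_c)=0$, so \eqref{vstatic} reads
\begin{equation}\label{cone}
\nabla^2u-u\Ric(g_c)=-\frac{\kappa}{n-1}g_c .
\end{equation}
Since $r\partial_r$ is a homothetic vector field, the map $(u,\kappa)\mapsto(r\partial_ru,2\kappa)$ preserves the finite-dimensional space of complex solutions. If this space is non-zero, it contains an eigenvector. Then $u=r^av$, where $v\neq0$ is a function on $Y$, and $(a-2)\kappa=0$. The mixed components of \eqref{cone} give $(a-1)dv=0$. If $v$ is constant, the components tangent to $Y$ show that $h$ is Einstein. Otherwise $a=1$ and $\kappa=0$, and these components give
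\[
\nabla^2_hv=v\big(\Ric(h)-(n-1)h\big).
\]
Taking the trace yields $\Delta_hv=-(n-1)v$. It follows that the real and imaginary parts of $v$ solve the static equation for $h$. Both cases are excluded.
\end{proof}

\subsection{The Kottler collar}
We call a metric $h$ on $\Sp^{n-1}$ \emph{admissible} if $R(h)=(n-1)(n-2)$ and if, in the case $n\geq4$, it is neither Einstein nor static. For $n=3$ we always take the standard round metric. The Kottler metrics
\begin{equation}\label{kottler}
\frac{dr^2}{1+r^2-2mr^{2-n}}+r^2h
\end{equation}
have scalar curvature $-n(n-1)$.

\begin{prop}\label{prop-collar}
Let $\Omega$ be the complement of an open ball in a closed connected manifold $X$ of dimension $n\geq3$, and let $h$ be an admissible metric on $\partial\Omega=\Sp^{n-1}$. For every sufficiently small $r_0>0$ there is $m_0>0$ with the following property. If $0<m<m_0$, then $\Omega$ has a smooth metric of scalar curvature $-n(n-1)$ that is given by \eqref{kottler} near $\partial\Omega$, where $\partial\Omega=\{r=r_0\}$ and $r$ increases into $\Omega$.
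\end{prop}

\begin{proof}
It is enough to find one such radius $r_0$. Any smaller radius is then obtained, for small $m$, by attaching a piece of \eqref{kottler}.

\emph{The case $n=3$.} We begin with a metric on $\Sp^3$ that has scalar curvature $-6$ and is hyperbolic on an open set. For functions $\rho(t)>0$ and $w(t)$, the metric
\begin{equation}\label{torus}
dt^2+\rho^{4/3}\big(e^{2w}d\theta_1^2+e^{-2w}d\theta_2^2\big)
\end{equation}
has scalar curvature $-\frac83\rho''/\rho-2(w')^2$. The choice $\rho=(\sinh t\cosh t)^{3/4}$, $w=\frac12\log\tanh t$ gives the hyperbolic metric $dt^2+\sinh^2t\,d\theta_1^2+\cosh^2t\,d\theta_2^2$. This $\rho$ is concave near $t=0$. Choose a smooth positive concave function $\rho$ on an interval $(0,\ell)$ that agrees with it near $0$ and satisfies $\rho(\ell-t)=\rho(t)$. Continue the hyperbolic $w$ by solving
\[
w'=\Big(3-\frac{4\rho''}{3\rho}\Big)^{1/2}.
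\]
Then \eqref{torus} has scalar curvature $-6$, and $w(\ell-t)=w_0-w(t)$ for a constant $w_0$. Give $\theta_1$ period $2\pi$ and $\theta_2$ period $2\pi e^{w_0}$. The metric extends smoothly to $\Sp^3$ and is hyperbolic near the circles $t=0$ and $t=\ell$. It is not Einstein, since $\Sp^3$ has no hyperbolic metric.

The manifold $X$ also has a non-Einstein metric of scalar curvature $-6$. To find one, take a metric of negative scalar curvature \cite{lohkamp}, perturb it so that it is not conformally flat, and make the scalar curvature constant by a conformal change.

Apply Theorem \ref{thm-sum} to these two metrics, with domains given by Lemma \ref{lem-puncture}. In $\Sp^3$ we remove two small balls, one on which the metric is hyperbolic and one on which it is not Einstein. We obtain a non-Einstein metric $g_0$ on $X\#\Sp^3\cong X$ with $R(g_0)=-6$ that has the form $(1+r^2)^{-1}dr^2+r^2h$ near a point.

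Choose $r_0$ so small that this expression holds for $r\leq4r_0$ and that $g_0$ is not $V$-static on the interior of $\Omega=X\setminus\{r<r_0\}$. Use a fixed cut-off function to interpolate between \eqref{kottler} on $\{r\leq2r_0\}$ and $g_0$ outside $\{r\leq3r_0\}$. The resulting metrics $g_m$ converge smoothly to $g_0$ on $\Omega$ as $m\to0$, and $-6-R(g_m)$ is supported in $\{2r_0\leq r\leq3r_0\}$. Theorem \ref{thm-local} completes the proof in this case.

\emph{The case $n\geq4$.} Attach $(0,1]\times\Sp^{n-1}$ to $\Omega$ along $\{1\}\times\Sp^{n-1}$. Choose a metric $g_0$ on the resulting manifold that equals $(1+r^2)^{-1}dr^2+r^2h$ for small $r$. By Lohkamp's theorem \cite[Theorem 1]{lohkamp}, scalar curvature can be pushed below a prescribed smaller function on an open set, without raising it anywhere, by a change of metric in an arbitrarily small neighborhood of that set. So we may assume that $R(g_0)$ lies between two negative constants. Small and large positive constants are then sub- and supersolutions of
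\[
-\frac{4(n-1)}{n-2}\Delta_{g_0}u+R(g_0)u+n(n-1)u^{\frac{n+2}{n-2}}=0 .
\]
Solving on an exhaustion and passing to a limit gives a smooth solution $u$ that lies between two positive constants. The metric $g_1=u^{4/(n-2)}g_0$ has scalar curvature $-n(n-1)$.

Let $\Phi_\delta(r,y)=(\delta r,y)$. By interior estimates, there is a sequence $\delta\to0$ along which $u\circ\Phi_\delta$ converges smoothly on compact subsets of $(0,\infty)\times\Sp^{n-1}$. The limit is bounded and harmonic for the cone metric $g_c$. Separation of variables shows that it is a constant $u_0>0$. Put $\epsilon=\delta u_0^{2/(n-2)}$. The metrics
\[
\epsilon^{-2}\Phi_\delta^*g_1\qquad\text{and}\qquad\frac{dr^2}{1+\epsilon^2r^2-2m'r^{2-n}}+r^2h
\]
both have scalar curvature $-n(n-1)\epsilon^2$. Both converge smoothly to $g_c$ on $[1,4]\times\Sp^{n-1}$ as $m'\to0$ and $\delta\to0$ along the sequence.

Interpolate between the second metric on $\{r\leq2\}$ and the first on $\{r\geq3\}$. By Lemma \ref{lem-cone} and Theorem \ref{thm-local}, for one fixed small $\delta$ and all small $m'$ we can restore the scalar curvature to $-n(n-1)\epsilon^2$ by a deformation compactly supported in $\{1<r<4\}$. Discard $\{r<1\}$ and undo the scaling. This proves the assertion with $r_0=\epsilon$ and $m=\epsilon^{n-2}m'$.
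\end{proof}

\section{Gluing an expanding universe to a contracting one}\label{sec-gluing}

A \emph{cap} is a compact connected spin $n$-manifold $Z$ with boundary $\Sp^{n-1}$, together with a metric of positive scalar curvature that is a product near the boundary and induces an admissible metric $h$ on it. A ball with a standard torpedo metric is a cap when $n=3$. For $n\geq4$, the condition that $h$ be admissible can always be met by adding a collar and rescaling; see Appendix \ref{app}.

Let $X_\pm$ be closed connected spin $n$-manifolds. Write $M=X_-\#X_+=\Omega_-\cup\Omega_+$, where $\Omega_\pm$ is the complement of a ball in $X_\pm$. Given a cap $Z$, form the closed spin manifolds
\[
X_-'=\Omega_-\cup Z,\qquad X_+'=\overline Z\cup\Omega_+ .
\]
Here $Z$ is oriented compatibly with $\Omega_-$, and $\overline Z$ has the opposite orientation. Let $\pi_\pm:\Omega_\pm\to X_\pm$ be a smooth degree one map that collapses a neighborhood of the boundary to the center of the removed ball. We extend it by this constant to $M$ and to $X'_\pm$. In odd dimensions we also write $\pi_\pm$ for its product with the identity of $\Sp^1$.

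\begin{thm}\label{thm-gluing}
For every cap $Z$ there is $(g,K)\in\V^*(M)$ such that, for all bundles $E^\pm$ on $X_\pm^\sharp$,
\begin{align*}
\nu(g,K;\pi_-^*E^-)&=\ind\big((X_-')^\sharp,\pi_-^*E^-\big),\\
\nu(g,-K;\pi_+^*E^+)&=\ind\big((X_+')^\sharp,\pi_+^*E^+\big).
\end{align*}
\end{thm}

The proof occupies the rest of this section.

\subsection{The vacuum data}
Let $Y=\Sp^{n-1}$, and define $\lambda>0$ by letting $4\lambda^2$ be the minimum of the scalar curvature of $Z$. In particular $R(h)\geq4\lambda^2$. Fix a smooth non-decreasing function $\beta$ with $\beta=0$ on $[0,\frac18]$ and $\beta=1$ on $[\frac14,\infty)$, and put $P(r)=r\beta(r/r_0)$. We choose $r_0\leq\frac12$ so small that Proposition \ref{prop-collar} applies to both $\Omega_\pm$ and that
\begin{equation}\label{small}
rP'(r)+(n-1)P(r)\leq\lambda\qquad\text{for }0<r\leq r_0 .
\end{equation}
The mass $m$ will be chosen last. We always assume that it is in the range given by Proposition \ref{prop-collar} and that $r_m:=(2m)^{1/(n-2)}<r_0/8$.

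On $\Omega_\pm$ we take the metric $g$ of Proposition \ref{prop-collar} and $K=\pm g$. We continue these data to $(r_m,r_0]\times Y$ by
\begin{equation}\label{neck}
g=\frac{dr^2}{F}+r^2h,\qquad K=\pm\Big(P'\,\frac{dr^2}{F}+rP\,h\Big),\qquad F=1+P^2-2mr^{2-n}.
\end{equation}
This is a smooth continuation, since $P=r$ near $r_0$.

To check the constraints, write $g=ds^2+r^2h$ and $K=a\,ds^2+rp\,h$, and let a dot denote $d/ds$. Because $R(h)=(n-1)(n-2)$, equations \eqref{constraints} become
\[
\ddot r=ap+\frac{n-2}{2r}\big(1-\dot r^2+p^2\big),\qquad\dot p=a\dot r .
\]
They hold for $p=\pm P$, $a=\pm P'$, and $\dot r^2=F$, since then $\ddot r=PP'+(n-2)mr^{1-n}$.

For $r\leq r_0/8$ we have $K=0$, and $g$ is the Schwarzschild metric of mass $m$ with cross-section $(Y,h)$. This metric extends smoothly by reflection across $r=r_m$. We can therefore join the two copies of \eqref{neck} to form a neck $N$. The result is a smooth solution $(g,K)$ of \eqref{constraints} on $M\cong\Omega_-\cup N\cup\Omega_+$. We take $\pi_\pm$ to be constant on $N$.

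Near $r=r_m$ we have $\hn=\nabla$ and $\Ric(g)(\partial_s,\partial_s)=-(n-1)\ddot r/r\neq0$. A Riemannian metric with a non-zero parallel spinor is Ricci-flat. Thus $(g,K)\in\V^*(M)$ by Lemma \ref{lem-parallel}.

\subsection{A spectral gap independent of the mass}
Let $E=\pi_-^*E^-$. This bundle is flat on $N^\sharp$, since there it is pulled back from a point or a circle. Choose a smooth function $\phi$ on $M$ with $\phi=r$ on $N$ and $\phi\geq r_0$ on $\Omega_\pm$, and put
\[
\tilde g=\phi^{-2}g,\qquad f=\tfrac12\phi\tr_gK,\qquad f_0=\tfrac18nr_0 .
\]
On $N$ we have $\tilde g=dt^2+h$, where $dt=\pm dr/(r\sqrt F)$ on the side of $\Omega_\pm$ and $t=0$ at $r=r_m$. The set $\{r\leq r_0/8\}$ is a cylinder $C=[-T,T]\times Y$ with $T\geq\log(r_0/(8r_m))$. So $T\to\infty$ as $m\to0$.

The function $f$ vanishes on $C$, and $\pm f\geq0$ on the side of $\Omega_\pm$. We have $|f|\geq f_0$ outside $\{r\leq r_0/4\}$, and $|f|\leq\lambda/2$ on $N$ by \eqref{small}. Choose $0<c<\min\{1,\lambda\}$ so that
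\begin{equation}\label{choice}
\frac{2c}{\lambda}+\Big(1+\frac2\lambda\Big)\Big(\frac{3c}{2f_0}\Big)^{1/2}<1 ,
\end{equation}
and then fix $m$ so small that $T>1/c$. These choices do not depend on $E$.

For $0\leq z\leq1$, let $G_z=\tilde g$ if $n$ is even and $G_z=\tilde g+\phi^{-2z}d\theta^2$ if $n$ is odd. Thus $G_1=\phi^{-2}g^\sharp$ and $G_0=\tilde g^\sharp$.

\begin{lemma}\label{lem-gap}
For $0\leq z\leq1$ we have $\|B(G_z,f)\psi\|\geq c\|\psi\|$ for all $\psi\in H^1$.
\end{lemma}

\begin{proof}
Each component of $\{r_0/4\leq r\leq r_0\}$ has $t$-length at least $(1+r_0^2)^{-1/2}\log4>1$. So there is a Lipschitz function $0\leq\eta\leq1$ with $|d\eta|\leq1$ that equals $1$ on $\{r\leq r_0/4\}$ and has compact support in the interior of $N$. Let $\chi=t/T$ on $C$, extended by $\pm1$ on the side of $\Omega_\pm$. Assume that $\|\psi\|=1$. Put $b=\|B(G_z,f)\psi\|$, and let $q$ be the $L^2$ norm of $\psi$ on $\{\eta<1\}$.

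The manifold $(N^\sharp,G_z)$ is the Riemannian product of $(Y,h)$ with an interval or a surface, and $E$ is flat on it. So $D$ is the sum of two anticommuting formally self-adjoint operators there, one of which is the Dirac operator along $Y$. The Lichnerowicz formula on $Y$ gives $\|D(\eta\psi)\|\geq\lambda\|\eta\psi\|$. Since
\[
D(\eta\psi)=\eta B(G_z,f)\psi-f\Gamma\eta\psi+d\eta\cdot\psi,
\]
we find that $\frac\lambda2\|\eta\psi\|\leq b+q$. On the other hand, $\chi f\geq0$ everywhere and $\chi f\geq f_0$ on $\{\eta<1\}$. So \eqref{sign} gives $f_0q^2\leq b+\frac1{2T}\leq b+\frac c2$. Combining these estimates, we obtain
\[
1\leq\|\eta\psi\|+q\leq\frac{2b}\lambda+\Big(1+\frac2\lambda\Big)\Big(\frac{2b+c}{2f_0}\Big)^{1/2}.
\]
By \eqref{choice}, this forces $b>c$.
\end{proof}

In dimension $d$, the conformal covariance of the Dirac operator gives
\[
B(\varphi^{-2}G,\varphi v)\big(\varphi^{\frac{d-1}2}\psi\big)=\varphi^{\frac{d+1}2}B(G,v)\psi
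\]
for functions $\varphi>0$ and $v$, under the pointwise identification of spinors. Since $B(G_1,f)$ is invertible, so is $B(\phi^{-2z}g^\sharp,\frac12\phi^z\tr_gK)$ for $0\leq z\leq1$. Lemmas \ref{lem-nu} and \ref{lem-gap} now show that $\nu(g,K;E)$ is defined and that
\begin{equation}\label{conformal}
\nu(g,K;E)=\nu(G_1,f;E)=\nu(\tilde g^\sharp,f;E).
\end{equation}

\subsection{Computation of the invariant}
We use a cut-and-paste argument familiar from relative index theory; cf. \cite{gl-complete,bunke}. Write $(M,\tilde g)=A_-\cup C\cup A_+$ with $\Omega_\pm\subset A_\pm$, and consider the closed Riemannian spin manifolds
\begin{align*}
M_1&=A_-\cup C\cup A_+, & M_2&=\overline Z\cup C\cup Z,\\
M_3&=A_-\cup C\cup Z, & M_4&=\overline Z\cup C\cup A_+ .
\end{align*}
On each of them, extend $f$ by zero and $\pi_-$ by its constant value. This defines functions $f_i$ and bundles $E_i=\pi_-^*E^-$ on $M_i^\sharp$. Let $B_i(s)=D+((1-s)f_i+s)\Gamma$ be the corresponding operators.

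Choose a smooth function $\alpha$ on $[-T,T]$ that equals $0$ near $-T$ and $\pi/2$ near $T$, with $|\alpha'|\leq1/T$. We define a unitary map $U$ from pairs $(\psi_1,\psi_2)$ of twisted spinors on $M_1^\sharp\sqcup M_2^\sharp$ to pairs $(\psi_3,\psi_4)$ on $M_3^\sharp\sqcup M_4^\sharp$. Over $C$, put
\[
\psi_3=\cos\alpha\,\psi_1-\sin\alpha\,\psi_2,\qquad\psi_4=\sin\alpha\,\psi_1+\cos\alpha\,\psi_2 .
\]
Put $\psi_3=\psi_1$ over $A_-$, $\psi_4=\psi_2$ over $\overline Z$, $\psi_3=-\psi_2$ over $Z$, and $\psi_4=\psi_1$ over $A_+$. The four operators $B_i(s)$ agree over $C$. Hence
\[
U^{-1}\big(B_3(s)\oplus B_4(s)\big)U=\big(B_1(s)\oplus B_2(s)\big)+Q,
\]
where $Q$ is a self-adjoint operator of order zero, independent of $s$, with $\|Q\|\leq\sup|\alpha'|<c$.

Neither $B_1(s)$ nor $B_2(s)$ has spectrum in $(-c,c)$ when $s=0$ or $s=1$. For $B_1(0)$ this is Lemma \ref{lem-gap}. For $B_2(0)$ it follows from the Lichnerowicz formula, as $E_2$ is flat and $M_2$ has scalar curvature at least $4\lambda^2$. For $s=1$ it follows from $B_i(1)^2=D^2+1$. So adding $zQ$, $0\leq z\leq1$, is a homotopy with invertible endpoints. In particular $B_3(0)$ and $B_4(0)$ are invertible, and the spectral flows $\nu_i$ of the four paths satisfy
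\[
\nu_1+\nu_2=\nu_3+\nu_4 .
\]
Now $f_2=0$, $f_4\geq0$, and $f_3\leq0$. By Lemma \ref{lem-nu}, we have $\nu_2=\nu_4=0$ and $\nu_3=\ind(M_3^\sharp,E_3)$. Since $M_3\cong X_-'$, the first formula of Theorem \ref{thm-gluing} follows from \eqref{conformal}. The second follows by applying the same argument to $(g,-K)$ with the two sides interchanged. \qed

\section{Proof of Theorems \ref{thm-three} and \ref{thm-large}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Apply Theorem \ref{thm-gluing} with a cap whose underlying manifold is the standard ball. Then $X_\pm'=X_\pm$, and $\pi_\pm:X'_\pm\to X_\pm$ is homotopic to the identity. Let $E_j^\pm$ be almost flat sequences on $X_\pm^\sharp$ with non-zero indices. The maps $\pi_\pm$ on $M^\sharp$ do not depend on $j$, so the sequences $\pi_\pm^*E_j^\pm$ are almost flat. For all $j$ we have
\[
\nu(g,K;\pi_-^*E_j^-)=\ind(X_-^\sharp,E_j^-)\neq0,\qquad\nu(g,-K;\pi_+^*E_j^+)=\ind(X_+^\sharp,E_j^+)\neq0 .
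\]
Thus the set $\mathcal U$ of Theorem \ref{thm-criterion} is non-empty. It consists of mixed data, and it is open and closed in the open subset $\V^*(M)$ of $\V(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-three}]
Write $M=X_-\#X_+$, where each summand has an aspherical prime factor. Both summands are large by Example \ref{ex-three}. Their fundamental groups are infinite, so the separating sphere is essential and $\pi_2(M)\neq0$. By Proposition \ref{prop-three}, $\V^*(M)=\V(M)$. Hence the set $\mathcal U$ from the preceding proof is open and closed in $\V(M)$.
\end{proof}

\section{Vacuum spacetimes with spherical topology and no maximal slice}

We now use caps that are not balls. For $n=4k\geq8$, Carr \cite{carr} constructed compact connected spin manifolds $Z_l$, $l\in\mathbb N$, with boundary $\Sp^{n-1}$ and with the following two properties; the case $n=8$ goes back to \cite{gl-complete}. Each $Z_l$ has a metric of positive scalar curvature that is a product near the boundary. The closed manifolds obtained by attaching a ball to the $Z_l$ have pairwise distinct $\hat A$-genera. By Appendix \ref{app}, we may take the $Z_l$ to be caps.

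\begin{proof}[Proof of Theorem \ref{thm-sphere}]
Apply Theorem \ref{thm-gluing} with $X_-=\Sp^n$, $X_+=M$, and $Z=Z_l$. Put $a_l=\hat A(X_-')$, so that $|a_l|\to\infty$. The disjoint union $X_-'\sqcup X_+'$ is spin bordant to $M$, and hence $\hat A(X_+')=\hat A(M)-a_l$. Let $\mathbb C$ denote the trivial line bundle. Theorem \ref{thm-gluing} shows that
\[
\mathcal U_l=\big\{(g,K)\in\V^*(M):\nu(g,K;\mathbb C)=a_l,\ \ \nu(g,-K;\mathbb C)=\hat A(M)-a_l\big\}
\]
is non-empty. It is open and closed in $\V^*(M)$ by Proposition \ref{prop-coercive}. If $a_l\notin\{0,\hat A(M)\}$, it consists of mixed data, by Theorem \ref{thm-criterion} with $E_j^\pm=\mathbb C$. Different values of $a_l$ give disjoint sets.
\end{proof}

\begin{remark}
One form of the closed universe recollapse conjecture of Barrow, Galloway, and Tipler \cite{bgt} predicts, in the vacuum case, that every maximal globally hyperbolic spacetime with slices $\Sp^3$ or $\Sp^1\times\Sp^2$ contains a maximal slice. Theorem \ref{thm-sphere} shows that the corresponding statement for $\Sp^{4k}$ and $\Sp^1\times\Sp^{4k-1}$, $k\geq2$, fails on a non-empty open set of data. We do not settle the original conjecture. Nor do our results decide whether CMC slices are generic on three-manifolds with at most one aspherical prime factor.
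\end{remark}

\appendix

\section{Admissible boundary metrics}\label{app}

\begin{lemma}\label{lem-admissible}
Let $Y$ be a closed connected manifold of dimension $d\geq3$. Every metric $h_0$ of positive scalar curvature on $Y$ can be joined through such metrics to a metric $h$ with $R(h)=d(d-1)$ that is neither Einstein nor static.
\end{lemma}

\begin{proof}
Take normal coordinates $x$ for $h_0$ about a point, and let $e$ be the Euclidean metric in these coordinates. Let $0\leq\zeta\leq1$ be a cut-off function that equals $1$ near the origin and is supported in the unit ball. Put $h_s=h_0+s\zeta(x/\rho)(e-h_0)$ for $0\leq s\leq1$. As $\rho\to0$, these metrics converge uniformly to $h_0$. Their scalar curvatures stay bounded, and they agree with $R(h_0)$ outside the ball $B_\rho$. The Sobolev inequality gives $\int_{B_\rho}v^2\leq C\rho^2\|v\|_{H^1}^2$. So, for small $\rho$, the conformal Laplacians of all the $h_s$ are positive.

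The metric $h_1$ is flat near the origin. Let $\mathcal W$ denote the Weyl tensor if $d\geq4$ and the Cotton tensor if $d=3$. Choose a sequence of disjoint closed balls in the flat region that converge to the origin. Perturb $h_1$ in the interior of each ball so that $\mathcal W$ does not vanish at its center. If the perturbations are small and decrease fast enough, we obtain a smooth metric $h_2$, and the conformal Laplacian stays positive on the segment from $h_1$ to $h_2$. The support of $\mathcal W(h_2)$ has infinitely many components.

Conformal changes by the normalized positive first eigenfunctions turn the path from $h_0$ to $h_2$ into a path of metrics of positive scalar curvature. Within a conformal class, the factors $v>0$ for which multiplication by $v^{4/(d-2)}$ gives positive scalar curvature form a convex set. By the solution of the Yamabe problem \cite{lp}, we can thus join $h_0$ to a metric $h$ conformal to $h_2$ with $R(h)=d(d-1)$.

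Suppose that $h$ is static. The zero set of a static potential is a compact regular hypersurface, and $h$ is real-analytic in harmonic coordinates on its complement \cite{corvino}. This complement has finitely many components. On each of them, $\mathcal W(h)$ either vanishes identically or is non-zero on a dense set. So the support of $\mathcal W(h)$ has finitely many components. The same conclusion holds if $h$ is Einstein, since $h$ is then analytic everywhere. But the support of $\mathcal W$ is conformally invariant, a contradiction.
\end{proof}

Now let $Z$ have dimension $n\geq4$, boundary $\Sp^{n-1}$, and a metric of positive scalar curvature that is a product near the boundary. Let $\bar h_s$, $0\leq s\leq1$, be a path as in Lemma \ref{lem-admissible} that starts at the boundary metric. We may take it to be smooth and constant near its ends. For large $L$, the metric $dt^2+\bar h_{t/L}$ on $[0,L]\times\Sp^{n-1}$ has scalar curvature $R(\bar h_{t/L})+O(L^{-2})>0$. Attaching this collar turns $Z$ into a cap.

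\begin{thebibliography}{99}
\bibitem{ag} Ammann, B., Gl\"ockle, J.: Dominant energy condition and spinors on Lorentzian manifolds. In: \emph{Perspectives in Scalar Curvature}, Vol. 2. World Scientific, 2023
\bibitem{aps} Atiyah, M. F., Patodi, V. K., Singer, I. M.: Spectral asymmetry and Riemannian geometry. III. Math. Proc. Cambridge Philos. Soc. \textbf{79}, 71--99 (1976)
\bibitem{bgp} B\"ar, C., Ginoux, N., Pf\"affle, F.: \emph{Wave Equations on Lorentzian Manifolds and Quantization}. European Mathematical Society, 2007
\bibitem{bgt} Barrow, J. D., Galloway, G. J., Tipler, F. J.: The closed-universe recollapse conjecture. Mon. Not. Roy. Astron. Soc. \textbf{223}, 835--844 (1986)
\bibitem{bartnik} Bartnik, R.: Remarks on cosmological spacetimes and constant mean curvature surfaces. Comm. Math. Phys. \textbf{117}, 615--624 (1988)
\bibitem{bs} Bernal, A. N., S\'anchez, M.: Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions. Lett. Math. Phys. \textbf{77}, 183--197 (2006)
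\bibitem{bg} Bourguignon, J.-P., Gauduchon, P.: Spineurs, op\'erateurs de Dirac et variations de m\'etriques. Comm. Math. Phys. \textbf{144}, 581--599 (1992)
\bibitem{bunke} Bunke, U.: A $K$-theoretic relative index theorem and Callias-type Dirac operators. Math. Ann. \textbf{303}, 241--279 (1995)
\bibitem{carr} Carr, R.: Construction of manifolds of positive scalar curvature. Trans. Amer. Math. Soc. \textbf{307}, 63--74 (1988)
\bibitem{cbg} Choquet-Bruhat, Y., Geroch, R.: Global aspects of the Cauchy problem in general relativity. Comm. Math. Phys. \textbf{14}, 329--335 (1969)
\bibitem{cd} Chru\'sciel, P. T., Delay, E.: Gluing constructions for asymptotically hyperbolic manifolds with constant scalar curvature. Comm. Anal. Geom. \textbf{17}, 343--381 (2009)
\bibitem{cgp} Chru\'sciel, P. T., Galloway, G. J., Pollack, D.: Mathematical general relativity: a sampler. Bull. Amer. Math. Soc. \textbf{47}, 567--638 (2010)
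\bibitem{cip} Chru\'sciel, P. T., Isenberg, J., Pollack, D.: Initial data engineering. Comm. Math. Phys. \textbf{257}, 29--42 (2005)
\bibitem{cpp} Chru\'sciel, P. T., Pacard, F., Pollack, D.: Singular Yamabe metrics and initial data with exactly Kottler--Schwarzschild--de Sitter ends. II. Generic metrics. Math. Res. Lett. \textbf{16}, 157--164 (2009)
\bibitem{corvino} Corvino, J.: Scalar curvature deformation and a gluing construction for the Einstein constraint equations. Comm. Math. Phys. \textbf{214}, 137--189 (2000)
\bibitem{cem} Corvino, J., Eichmair, M., Miao, P.: Deformation of scalar curvature and volume. Math. Ann. \textbf{357}, 551--584 (2013)
\bibitem{dh} Dilts, J., Holst, M.: When do spacetimes have constant mean curvature slices? arXiv:1710.03209
\bibitem{domainwall} Fukaya, H., Furuta, M., Matsuo, S., Onogi, T., Yamaguchi, S., Yamashita, M.: The Atiyah--Patodi--Singer index and domain-wall fermion Dirac operators. Comm. Math. Phys. \textbf{380}, 1295--1311 (2020)
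\bibitem{g1} Gl\"ockle, J.: On the space of initial values strictly satisfying the dominant energy condition. Math. Ann. \textbf{388} (2024)
\bibitem{g2} Gl\"ockle, J.: An enlargeability obstruction for spacetimes with both big bang and big crunch. arXiv:2111.02656
\bibitem{gl-spin} Gromov, M., Lawson, H. B., Jr.: Spin and scalar curvature in the presence of a fundamental group. I. Ann. of Math. (2) \textbf{111}, 209--230 (1980)
\bibitem{gl-complete} Gromov, M., Lawson, H. B., Jr.: Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. Publ. Math. IH\'ES \textbf{58}, 83--196 (1983)
\bibitem{kn} Kotschick, D., Neofytidis, C.: On three-manifolds dominated by circle bundles. Math. Z. \textbf{274}, 21--32 (2013)
\bibitem{lp} Lee, J. M., Parker, T. H.: The Yamabe problem. Bull. Amer. Math. Soc. \textbf{17}, 37--91 (1987)
\bibitem{lo} Ling, E., Ohanyan, A.: Examples of cosmological spacetimes without CMC Cauchy surfaces. Lett. Math. Phys. \textbf{114} (2024)
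\bibitem{lohkamp} Lohkamp, J.: Scalar curvature and hammocks. Math. Ann. \textbf{313}, 385--407 (1999)
\bibitem{novikov} Novikov, S. P.: The topology of foliations. Trudy Moskov. Mat. Obshch. \textbf{14}, 248--278 (1965)
\bibitem{witten} Witten, E.: A new proof of the positive energy theorem. Comm. Math. Phys. \textbf{80}, 381--402 (1981)
\end{thebibliography}
\end{document}
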